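\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\def\R{\mathbb{R}} \def\I{\mathbb{I}}
\def\<{\langle} \def\>{\rangle}
\def\bx{\hspace*{\fill}$\Box$\vspace{1ex}}
\def\tr{\operatorname{tr}}
\def\End{\mathrm{End}}
\def\M{\mathrm{M}_n}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{A superlinear lower bound for real sums of squares formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bilinear map $f:\R^n\times\R^n\to\R^N$ satisfying $|f(x,y)|=|x||y|$ exists with $N=n$
only for $n=1,2,4,8$. Hurwitz asked in 1898 how small $N$ can be in general. We prove that
$N\geqslant\frac15n^{7/6}$. Earlier lower bounds for arbitrary real coefficients are linear
in $n$.

We also draw consequences for vector products and for the growth of absolute valued algebras.
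\end{abstract}

\noindent
Mathematics Subject Classification: 11E25, 15A63, 15A69, 17A35, 17A80. \\
Keywords: Hurwitz problem, sums of squares, orthogonal multiplication, vector product, real
division algebra, partial transpose.

\section{Introduction}

An \emph{orthogonal multiplication} of size $[n,n,N]$ is a bilinear map
$f:\R^n\times\R^n\to\R^N$ such that $|f(x,y)|=|x||y|$ for all $x,y\in\R^n$. In coordinates,
this is an identity
\begin{equation}\label{sos}
  (x_1^2+\cdots+x_n^2)(y_1^2+\cdots+y_n^2)=z_1^2+\cdots+z_N^2
\end{equation}
in which each $z_k$ is a real bilinear form in $x$ and $y$. The least $N$ for which such an
identity exists is denoted by $n\ast n$.

Hurwitz \cite{hurwitz} proved that $n\ast n=n$ only for $n=1,2,4,8$, the dimensions of the
real numbers, the complex numbers, the quaternions and the octonions. This is the reason why
vector products are confined to the dimensions $0$, $1$, $3$ and $7$. The $7$-dimensional
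one underlies the classification of the flexible real division algebras, due to Benkart,
Britten and Osborn \cite{bbo}, Cuenca Mira et al.\ \cite{cuenca} and Darp\"o \cite{darpo}.
The present article is concerned with all the other dimensions, and with the question raised
by Hurwitz of how large $n\ast n$ is there. A general reference is \cite{shapiro}.

A bilinear map is called \emph{nonsingular} if it has no zero divisors. Orthogonal
multiplications are nonsingular, and a nonsingular map with $N=n$ is the same thing as a real
division algebra. The topological methods that restrict the dimension of such an algebra
(Hopf \cite{hopf}, Bott and Milnor \cite{bottmilnor}, Kervaire \cite{kervaire}) have been
developed to give $n\ast n\geqslant(2-o(1))n$; see \cite{james} and
\cite[Chapter~12]{shapiro}. However, multiplication of polynomials is a nonsingular map with
$N=2n-1$, so no argument based on nonsingularity alone can go further. In the other
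direction, the Hurwitz--Radon formulas give $n\ast n=O(n^2/\log n)$, and Hrube\v s
\cite{hrubes} has constructed identities (\ref{sos}) with complex coefficients and
$N=O(n^{1.62})$.

The closest earlier result is due to Hrube\v s, Wigderson and Yehudayoff \cite{hwy2}, who
proved that $N\geqslant cn^{6/5}$, for a constant $c>0$, when the forms $z_k$ have
\emph{integer} coefficients. Their proof is combinatorial, and rests on the fact that the
product of two basis vectors is then plus or minus a basis vector. For real coefficients, no
superlinear lower bound has to our knowledge been obtained before. We prove the following.

\begin{thm}\label{main}
  For every $n\geqslant1$, we have $n\ast n\geqslant\frac15\,n^{7/6}$.
\end{thm}

The exponent is smaller than that of \cite{hwy2}, and we do not claim that it is optimal. The
proof uses positivity throughout. It says nothing about complex coefficients, where a bound
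of this kind would imply exponential lower bounds for non-commutative arithmetic circuits
\cite{hwy1}.

The idea is to look at three copies of $f$ at once. The Gram matrix of $f$ is the sum of the
identity and a matrix with a skew symmetry. Because three is odd, the term of highest order
in the third tensor power of the Gram matrix vanishes on decomposable vectors. On the other
hand, if $N$ is small then $f$ itself supplies decomposable vectors on which the third tensor
power is large.

Section~\ref{gram} contains the parity argument. In Section~\ref{operators} we attach a number
$G$ to $f$. It is estimated from below and from above in Section~\ref{estimates}, and
Theorem~\ref{main} follows by comparing the two estimates. Consequences are collected in
Section~\ref{consequences}. We use the correspondence of Choi \cite{choi} between positive
matrices and completely positive maps. Testing a tensor power on entangled vectors is an idea
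familiar from Hayden and Winter \cite{hw}, and the general strategy of extracting structure
from many partial coincidences is in the spirit of \cite{hwy2} and of Gowers and Long
\cite{gl}. No results from these papers are needed in the proof.

The following notation is in force. All vector spaces are real and Euclidean, and
$e_1,\ldots,e_n$ is the standard basis of $\R^n$. Unless otherwise stated, indices run from $1$
to $n$. We write $\M$ for the space of $n\times n$-matrices, $\I$ for an identity matrix, and
$A^\ast$ for the adjoint of a linear map $A$. Spaces of linear maps carry the scalar product
$\<A,B\>=\tr(A^\ast B)$, with norm $\|A\|_2$, whereas $\|A\|$ is the operator norm. These
conventions apply also to linear maps between spaces of matrices. For symmetric $A$ and $B$,
the relation $A\leqslant B$ means that $B-A$ is positive semidefinite.

\section{The Gram matrix}\label{gram}

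In Sections~\ref{gram}--\ref{estimates}, $f:\R^n\times\R^n\to Z$ is a fixed orthogonal
multiplication, and $T:\R^n\otimes\R^n\to Z$ is the corresponding linear map. Replacing $Z$
with the image of $T$, we assume that $T$ is surjective, and set $N=\dim Z$. Note that
$N\geqslant n$.

An endomorphism $H$ of $\R^n\otimes\R^n$ has the entries
$H_{ij,kl}=\<e_i\otimes e_j,H(e_k\otimes e_l)\>$. Its \emph{partial transpose} $H^\Gamma$ is
defined by
\[ (H^\Gamma)_{ij,kl}=H_{kj,il}. \]
If $H$ is symmetric, then so is $H^\Gamma$. The \emph{Gram matrix} of $f$ is $\rho=T^\ast T$.
It is positive semidefinite of rank $N$, with entries
$\rho_{ij,kl}=\<f(e_i,e_j),f(e_k,e_l)\>$.

\begin{lma}\label{basic}
  The Gram matrix has the following properties.
  \begin{enumerate}
  \item $\rho+\rho^\Gamma=2\I$.
  \item $\sum_j\rho_{ij,kj}=n\delta_{ik}$ and $\sum_i\rho_{ij,il}=n\delta_{jl}$. In
    particular, $\tr\rho=n^2$.
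  \item $\|\rho\|\leqslant n$ and $\tr\rho^2\geqslant n^4/N$.
  \end{enumerate}
\end{lma}

\textit{Proof:} Polarising the identity $|f(x,y)|^2=|x|^2|y|^2$ in both variables gives
\[ \<f(x,y),f(x',y')\>+\<f(x',y),f(x,y')\>=2\<x,x'\>\<y,y'\>, \]
which is \textit{1}. The special cases $y=y'$ and $x=x'$ give \textit{2}. If
$w=\sum_ie_i\otimes w_i$, then $|Tw|\leqslant\sum_i|w_i|\leqslant\sqrt n\,|w|$, so
$\|\rho\|\leqslant n$. Finally, $(\tr\rho)^2\leqslant N\tr\rho^2$ since $\rho$ has rank $N$.
\bx

A vector $w\in(\R^n\otimes\R^n)^{\otimes3}$ has coordinates $w(i_1j_1,i_2j_2,i_3j_3)$. For
$m=1,2,3$, let $\rho_m$ denote $\rho$ acting on the $m$th factor. The next lemma is the key
to the theorem.

\begin{lma}\label{three}
  Suppose that $w(i_1j_1,i_2j_2,i_3j_3)=a(j_1,i_2,i_3)\,b(i_1,j_2,j_3)$ for some real arrays
  $a$ and $b$. Then
  \[ |T^{\otimes3}w|^2=\<w,(\rho_1\rho_2+\rho_1\rho_3+\rho_2\rho_3)w\>-2|w|^2. \]
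\end{lma}

\textit{Proof:} Set $\Omega=\rho-\I$. By Lemma~\ref{basic} and the symmetry of $\rho$,
\[ \Omega_{ij,kl}=-\Omega_{kj,il}=-\Omega_{il,kj}. \]
For $J\subset\{1,2,3\}$, the number $\<w,\prod_{m\in J}\Omega_m\,w\>$ is a sum over two copies
of each of the six indices. Interchange the two copies of $(j_1,i_2,i_3)$. This merely swaps
the two factors $a$, and leaves the factors $b$ and the entries of the identity matrices
unchanged, while each entry of $\Omega$ changes sign. Hence the number is zero when $|J|$ is
odd. It follows that
\[ |T^{\otimes3}w|^2=\<w,\rho_1\rho_2\rho_3w\>=|w|^2+\sum_{m<m'}\<w,\Omega_m\Omega_{m'}w\>, \]
and that $\<w,\rho_m\rho_{m'}w\>=|w|^2+\<w,\Omega_m\Omega_{m'}w\>$ for $m<m'$. \bx

\section{Operators on spaces of matrices}\label{operators}

Given an endomorphism $H$ of $\R^n\otimes\R^n$, define $\widehat H:\M\to\M$ by
\[ (\widehat HU)_{jl}=\sum_{i,k}H_{ij,kl}U_{ik}. \]
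The map $H\mapsto\widehat H$ is a linear bijection, and $\<\widehat H,\widehat K\>=\<H,K\>$.
Moreover, $\widehat{H^\Gamma}=\widehat H\tau$, where $\tau:U\mapsto U^\ast$ is the
transposition, and $\widehat\I\,U=(\tr U)\I$.

A linear map between spaces of matrices is \emph{completely positive} if it is of the form
$U\mapsto\sum_mK_mUK_m^\ast$. Such maps commute with transposition, and their composites and
adjoints are again completely positive. The first part of the next lemma is the real form of
Choi's correspondence \cite{choi}, and the second part is also standard.

\begin{lma}\label{cp}
  \begin{enumerate}
  \item The map $\widehat H$ is completely positive if and only if $H$ is symmetric and
    positive semidefinite.
  \item If $\Lambda:\M\to\M$ is completely positive and $\Lambda\I=\Lambda^\ast\I=n\I$, then
    $\|\Lambda\|\leqslant n$.
  \end{enumerate}
\end{lma}

\textit{Proof:} The equation $\widehat HU=\sum_mK_mUK_m^\ast$ for all $U$ says that
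$H_{ij,kl}=\sum_m(K_m)_{ji}(K_m)_{lk}$. This proves \textit{1}. For \textit{2}, let
$\Lambda U=\sum_mK_mUK_m^\ast$. Then $\<V,\Lambda U\>=\sum_m\<VK_m,K_mU\>$, and we have
$\sum_m\|VK_m\|_2^2=n\|V\|_2^2$ and $\sum_m\|K_mU\|_2^2=n\|U\|_2^2$. Now apply the
Cauchy--Schwarz inequality. \bx

Any linear map $g:\R^n\otimes\R^n\to Z$ has left and right multiplication maps
$L_i^g:y\mapsto g(e_i\otimes y)$ and $R_j^g:x\mapsto g(x\otimes e_j)$. They give rise to
completely positive maps $\varphi_g,\psi_g:\M\to\End(Z)$, namely
\[ \varphi_gV=\sum_iL_i^gV(L_i^g)^\ast\qquad\mbox{and}\qquad
   \psi_gU=\sum_jR_j^gU(R_j^g)^\ast. \]

\begin{lma}\label{formulas}
  Let $g,h:\R^n\otimes\R^n\to Z$ be linear maps such that $\gamma=h^\ast g$ is symmetric.
  \begin{enumerate}
  \item $\varphi_h^\ast\psi_g=\widehat H$, where $H=(\gamma^\Gamma)^2$.
  \item $(\psi_h^\ast\psi_gU)_{ii'}=\sum_{j,l,k,k'}\gamma_{ij,kl}\,\gamma_{i'j,k'l}\,U_{kk'}$.
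  \item $(\varphi_h^\ast\varphi_gV)_{jj'}=
    \sum_{i,k,l,l'}\gamma_{ij,kl}\,\gamma_{ij',kl'}\,V_{ll'}$.
  \end{enumerate}
\end{lma}

\textit{Proof:} We have
\[ \gamma_{ij,kl}=\big((L_i^h)^\ast R_l^g\big)_{jk}=\big((R_j^h)^\ast R_l^g\big)_{ik}
   =\big((L_i^h)^\ast L_k^g\big)_{jl}. \]
This gives \textit{2} and \textit{3} directly. It also shows that the coefficient of $U_{kk'}$
in $(\varphi_h^\ast\psi_gU)_{jj'}$ is
\[ \sum_{i,l}\gamma_{ij,kl}\,\gamma_{ij',k'l}
   =\sum_{i,l}(\gamma^\Gamma)_{kj,il}(\gamma^\Gamma)_{k'j',il}
   =\big((\gamma^\Gamma)^2\big)_{kj,k'j'}, \]
which proves \textit{1}. \bx

The endomorphism $S=TT^\ast$ of $Z$ is positive definite, and its eigenvalues are the non-zero
eigenvalues of $\rho$. Let $\sigma$ be the positive semidefinite square root of $\rho$, and
$\Pi$ the orthogonal projection onto the image of $\rho$. Then
\[ \sigma=T^\ast S^{-1/2}T\qquad\mbox{and}\qquad\Pi=T^\ast S^{-1}T. \]
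From now on we take $g=S^{-1/4}T$, so that $g^\ast g=\sigma$, and write
\[ \theta=\widehat\rho,\qquad\varphi=\varphi_g,\qquad\psi=\psi_g. \]
Lemma~\ref{basic} gives $\theta\I=\theta^\ast\I=n\I$. Since $\sigma^2=\rho$,
Lemmas~\ref{formulas} and \ref{basic} give $\varphi^\ast\varphi\I=\psi^\ast\psi\I=n\I$. Hence,
by Lemma~\ref{cp},
\begin{equation}\label{norms}
  \|\theta\|\leqslant n,\qquad\|\varphi\|\leqslant\sqrt n,\qquad\|\psi\|\leqslant\sqrt n.
\end{equation}

The number to be estimated is
\[ G=\|\psi\theta^\ast\|_2^2=\|\theta\psi^\ast\|_2^2. \]
Replacing $f$ with the opposite multiplication $(x,y)\mapsto f(y,x)$ interchanges $\varphi$
with $\psi$, and $\theta$ with $\theta^\ast$. We may therefore assume that
\begin{equation}\label{wlog}
  \|\varphi\theta\|_2^2\leqslant G.
\end{equation}

\section{The two estimates}\label{estimates}

\subsection{The estimate from below}

\begin{prop}\label{lower}
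  If $N\leqslant n^2/4$, then $G\geqslant n^7/(16N^3)$.
\end{prop}

\textit{Proof:} Set $\mu=\tr\rho^2$. By Lemma~\ref{basic}, $\mu\geqslant n^4/N\geqslant4n^2$.
Let $h=S^{1/4}T$, so that $h^\ast g=\rho$. By Lemmas~\ref{formulas} and \ref{basic},
\[ \<\varphi_h,\psi\theta^\ast\>=\<\theta,\varphi_h^\ast\psi\>=\<\rho,(\rho^\Gamma)^2\>
   =\tr\big(\rho(\rho-2\I)^2\big). \]
The Cauchy--Schwarz inequality, applied to the eigenvalues of $\rho$, gives
\[ \tr\big(\rho(\rho-2\I)^2\big)\geqslant\frac{\big(\tr(\rho(\rho-2\I))\big)^2}{\tr\rho}
   =\frac{(\mu-2n^2)^2}{n^2}\geqslant\frac{\mu^2}{4n^2}. \]

Next, write $L_i$ for the map $y\mapsto f(e_i,y)$. By Lemma~\ref{basic}, the maps
$L_i/\sqrt n$ are orthonormal, and clearly $\sum_kL_kL_k^\ast=S$. Bessel's inequality now
yields
\[ \|\varphi_h\|_2^2=\sum_{i,k}\<L_i^h,L_k^h\>^2=\sum_{i,k}\<L_i,S^{1/2}L_k\>^2
   \leqslant n\sum_k\|S^{1/2}L_k\|_2^2=n\tr S^2=n\mu. \]
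Consequently,
\[ G\geqslant\frac{\<\varphi_h,\psi\theta^\ast\>^2}{\|\varphi_h\|_2^2}
   \geqslant\frac{\mu^3}{16n^5}\geqslant\frac{n^7}{16N^3}. \]
\bx

\subsection{The estimate from above}

For each pair of indices $k,l$, define $w^{kl}\in(\R^n\otimes\R^n)^{\otimes3}$ by
\[ w^{kl}(i_1j_1,i_2j_2,i_3j_3)=\sigma_{i_3j_1,i_2l}\;\sigma_{kj_3,i_1j_2}. \]
The first factor depends only on $(j_1,i_2,i_3)$ and the second only on $(i_1,j_2,j_3)$, so
Lemma~\ref{three} applies to each of these vectors.

\begin{lma}\label{pairs}
  We have $\sum_{k,l}|T^{\otimes3}w^{kl}|^2\leqslant3nG$.
\end{lma}

\textit{Proof:} Set $P_{mm'}=\sum_{k,l}\<w^{kl},\rho_m\rho_{m'}w^{kl}\>$. By
Lemma~\ref{three}, it suffices to show that each of $P_{12}$, $P_{13}$ and $P_{23}$ is at most
$nG$. Primes denote the indices of the second copy of $w^{kl}$. In each case, we first sum
over $k$, $l$ and the two indices of the factor on which $\rho$ does not act.

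In $P_{13}$, these sums are
\begin{align*}
  \sum_{l,i_2}\sigma_{i_3j_1,i_2l}\,\sigma_{i_3'j_1',i_2l}&=\rho_{i_3j_1,i_3'j_1'},\\
  \sum_{k,j_2}\sigma_{kj_3,i_1j_2}\,\sigma_{kj_3',i_1'j_2}&=
  \big((\sigma^\Gamma)^2\big)_{i_1j_3,i_1'j_3'}.
\end{align*}
The remaining factors are $\rho_{i_1j_1,i_1'j_1'}$ and $\rho_{i_3j_3,i_3'j_3'}$. Summing the
three factors $\rho$ over $j_1,j_1',i_3,i_3'$ gives the coefficient of $U_{i_1i_1'}$ in
$(\theta\theta^\ast\theta U)_{j_3j_3'}$. Hence, by Lemma~\ref{formulas},
$P_{13}=\<\theta\theta^\ast\theta,\varphi^\ast\psi\>$.

In $P_{12}$, the sums are
\begin{align*}
  \sum_{l,i_3}\sigma_{i_3j_1,i_2l}\,\sigma_{i_3j_1',i_2'l}&=
  \big((\sigma^\Gamma)^2\big)_{i_2j_1,i_2'j_1'},\\
  \sum_{k,j_3}\sigma_{kj_3,i_1j_2}\,\sigma_{kj_3,i_1'j_2'}&=\rho_{i_1j_2,i_1'j_2'},
\end{align*}
and the remaining factors are $\rho_{i_1j_1,i_1'j_1'}$ and $\rho_{i_2j_2,i_2'j_2'}$. In the
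same way we obtain $P_{12}=\<\theta\theta^\ast\theta,\varphi^\ast\psi\>$. By (\ref{norms}) and
(\ref{wlog}),
\[ P_{12}=P_{13}=\tr\big((\theta\psi^\ast)(\varphi\theta)\theta^\ast\big)
   \leqslant\|\theta\psi^\ast\|_2\,\|\varphi\theta\|_2\,\|\theta\|\leqslant nG. \]

In $P_{23}$, the sums are
\[ \sum_{l,j_1}\sigma_{i_3j_1,i_2l}\,\sigma_{i_3'j_1,i_2'l}\qquad\mbox{and}\qquad
   \sum_{k,i_1}\sigma_{kj_3,i_1j_2}\,\sigma_{kj_3',i_1j_2'}. \]
By Lemma~\ref{formulas}, these are the coefficient of $U_{i_2i_2'}$ in
$(\psi^\ast\psi U)_{i_3i_3'}$ and the coefficient of $V_{j_2j_2'}$ in
$(\varphi^\ast\varphi V)_{j_3j_3'}$ respectively. The remaining factors are
$\rho_{i_2j_2,i_2'j_2'}$ and $\rho_{i_3j_3,i_3'j_3'}$. Therefore
\[ P_{23}=\<\theta\psi^\ast\psi,\varphi^\ast\varphi\theta\>=\|\varphi\theta\psi^\ast\|_2^2
   \leqslant\|\varphi\|^2G\leqslant nG. \]
\bx

Define the endomorphisms $Q$ and $K$ of $\R^n\otimes\R^n$ by
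\[ \widehat Q=\theta\psi^\ast\psi\qquad\mbox{and}\qquad K=(\rho-2\I)\sigma. \]
By Lemma~\ref{cp}, $Q$ is positive semidefinite. Moreover, by (\ref{norms}),
\begin{equation}\label{Q}
  \<Q,\rho\>=\<\theta\psi^\ast\psi,\theta\>=G\qquad\mbox{and}\qquad
  \|Q\|_2\leqslant\|\theta\psi^\ast\|_2\|\psi\|\leqslant\sqrt{nG}.
\end{equation}

\begin{lma}\label{pairing}
  We have $\<Q,K\>\leqslant\sqrt{3n^3NG}+2n^{7/2}$.
\end{lma}

\textit{Proof:} Define $c^{kl}\in Z^{\otimes3}$ by
\[ c^{kl}=\sum_{p,q}S^{-1/2}f(e_p,e_l)\otimes f(e_p,e_q)\otimes f(e_k,e_q). \]
Using Lemma~\ref{basic} twice, we find that
\[ \sum_{k,l}|c^{kl}|^2=\sum_{k,l,p,q,p',q'}\Pi_{pl,p'l}\,\rho_{pq,p'q'}\,\rho_{kq,kq'}
   =n^2\tr\Pi=n^2N. \]
By Lemma~\ref{pairs} and the Cauchy--Schwarz inequality, the number
\[ \nu=\sum_{k,l}\<T^{\otimes3}w^{kl},c^{kl}\> \]
therefore satisfies $\nu\leqslant\sqrt{3n^3NG}$.

We now evaluate $\nu$. Written out, with summation over all indices,
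\[ \nu=\sum\big(\sigma_{i_1j_1,pl}\;\sigma_{i_3j_1,i_2l}\;\rho_{pq,i_2j_2}\big)
   \big(\rho_{kq,i_3j_3}\;\sigma_{kj_3,i_1j_2}\big). \]
Summing the first two factors over $j_1$ and $l$ gives, by Lemma~\ref{formulas}, the
coefficient of $U_{i_1i_3}$ in $(\psi^\ast\psi U)_{pi_2}$. Hence the first bracket, summed over
$j_1,l,p,i_2$, is the coefficient of $U_{i_1i_3}$ in $(\theta\psi^\ast\psi U)_{qj_2}$. This
coefficient is $Q_{i_1q,i_3j_2}=(Q^\Gamma)_{i_3q,i_1j_2}$. Since
$\rho_{kq,i_3j_3}=(\rho^\Gamma)_{i_3q,kj_3}$, the second bracket, summed over $k$ and $j_3$,
is $(\rho^\Gamma\sigma)_{i_3q,i_1j_2}$. As $\rho^\Gamma\sigma=-K$, we get
\[ \nu=-\<Q^\Gamma,K\>. \]

The self-adjoint map $\psi^\ast\psi$ commutes with $\tau$ and sends $\I$ to $n\I$. Thus
\[ \widehat Q\tau=\theta\tau\,\psi^\ast\psi=(2\widehat\I-\theta)\psi^\ast\psi
   =2n\widehat\I-\widehat Q, \]
that is, $Q^\Gamma=2n\I-Q$. It follows that $\<Q,K\>=\nu+2n\tr K$. Finally,
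$\tr K\leqslant\tr(\rho\sigma)\leqslant\|\sigma\|\tr\rho\leqslant n^{5/2}$. \bx

\begin{prop}\label{upper}
  If $n\geqslant8$, then $G\leqslant36\,n^{7/3}N$.
\end{prop}

\textit{Proof:} Set $t=n^{2/3}$, so that $t\geqslant4$. For every $x>0$,
\[ x\leqslant\frac2{\sqrt t}\,(x-2)\sqrt x+2t. \]
Indeed, if $x\geqslant t$ then $x-2\geqslant x/2$, and the first term on the right is at least
$x$. If $x<t$, we use $(x-2)\sqrt x\geqslant-2$ to see that the right hand side is at least
$2t-2\geqslant t$. Applying this to the non-zero eigenvalues of $\rho$, we obtain
\[ \rho\leqslant\frac2{\sqrt t}\,K+2t\,\Pi. \]
Now $Q$ is positive semidefinite and $\|\Pi\|_2=\sqrt N$. So (\ref{Q}) and
Lemma~\ref{pairing} give
\begin{align*}
  G=\<Q,\rho\>&\leqslant\frac2{\sqrt t}\Big(\sqrt{3n^3NG}+2n^{7/2}\Big)+2t\sqrt{nNG}\\
  &=(2\sqrt3+2)\,n^{7/6}\sqrt{NG}+4n^{19/6}.
\end{align*}
Write $G=u^2n^{7/3}N$ with $u\geqslant0$. Since $N\geqslant n\geqslant8$,
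\[ u^2\leqslant(2\sqrt3+2)u+4n^{5/6}/N\leqslant5.5\,u+3, \]
and hence $u\leqslant6$. \bx

\subsection{Proof of Theorem~\ref{main}}

If $n<8$, then $N\geqslant n\geqslant\frac15n^{7/6}$. If $N>n^2/4$, the inequality is also
clear. In the remaining case, Propositions~\ref{lower} and \ref{upper} give
\[ \frac{n^7}{16N^3}\leqslant G\leqslant36\,n^{7/3}N. \]
Thus $N^4\geqslant n^{14/3}/576$, and the theorem follows since $576<5^4$. \bx

\section{Consequences}\label{consequences}

Let $n\#n$ be the least $N$ for which there is a nonsingular bilinear map
$\R^n\times\R^n\to\R^N$. Since $n\#n\leqslant2n-1$, Theorem~\ref{main} shows that
multiplicativity of the norm is far more restrictive than absence of zero divisors.

\begin{cor}
  We have $(n\ast n)/(n\#n)\geqslant\frac1{10}\,n^{1/6}$. In particular, this quotient tends to
  infinity with $n$.
\end{cor}

Outside the dimensions $0$, $1$, $3$ and $7$, one may still ask for a vector product with
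values in a larger space. The next result shows that this space must grow superlinearly.

\begin{cor}
  Let $V$ and $W$ be finite-dimensional Euclidean spaces, and $\pi:V\wedge V\to W$ a linear map
  such that $|\pi(u\wedge v)|=1$ for every orthonormal pair $u,v\in V$. Then
  $\dim W\geqslant\frac15\lfloor\frac12\dim V\rfloor^{7/6}$.
\end{cor}

\textit{Proof:} Choose two mutually orthogonal subspaces of $V$, both of dimension
$\lfloor\frac12\dim V\rfloor$. The map $(u,v)\mapsto\pi(u\wedge v)$ restricts to an orthogonal
multiplication on their product. \bx

A real algebra with a norm satisfying $|xy|=|x||y|$ is called \emph{absolute valued}. Such
algebras can be infinite-dimensional, even when the norm comes from a scalar product (Urbanik
and Wright \cite{uw}).

\begin{cor}
  Let $A$ be an infinite-dimensional absolute valued algebra whose norm comes from a scalar
  product. Suppose that $A$ is generated as an algebra by a finite set, and let $d(m)$ be the
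  dimension of the span of all products of at most $m$ generators. Then there is a constant
  $c>0$ such that $d(m)\geqslant\exp(m^c)$ for all large $m$.
\end{cor}

\textit{Proof:} Let $A_m$ be the span in question. The multiplication of $A$ restricts to an
orthogonal multiplication $A_m\times A_m\to A_{2m}$, so $d(2m)\geqslant\frac15d(m)^{7/6}$. Since
$d$ is non-decreasing and unbounded, there is an $m_0$ such that
$d(2m)\geqslant d(m)^{8/7}$ and $d(m)\geqslant3$ for all $m\geqslant m_0$. Hence
$\log d(2^km_0)\geqslant(8/7)^k$ for all $k\geqslant0$, and any positive $c<\log_2(8/7)$ will
do. \bx

Finally, the existence of an identity (\ref{sos}) with given $n$ and $N$ is a first order
statement about the coefficient field. By Tarski's transfer principle, Theorem~\ref{main}
therefore holds over every real closed field, and hence over every ordered field.

\end{document}
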